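\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{teo}{Theorem}[section]
\newtheorem{defi}[teo]{Definition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{remark}[teo]{Remark}
\newtheorem*{mainthm*}{Main Theorem}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Gg}{\mathcal G}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Rr}{\mathcal R}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Uu}{\mathcal U}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\id}{id}

\title{Bifurcations around Latt\`es maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
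We prove that every Latt\`es map of $\P^2(\C)$ is an interior point of the bifurcation locus, and that every map close to it has a critical point in its small Julia set. The proof works in any dimension $k\geq 2$.
\end{abstract}

\maketitle

\section{Introduction and result}

Stable parameters are dense in every holomorphic family of rational maps. This was proved by Lyubich \cite{Ly} and by Ma\~n\'e, Sad and Sullivan \cite{MSS}, and DeMarco \cite{DeM} later identified the remaining parameters with the support of the $dd^c$ of the Lyapunov exponent. The corresponding theory for endomorphisms of $\P^k$ is due to Berteloot, Bianchi and Dupont \cite{BBD} (see also \cite{BJX}). The \emph{bifurcation locus} of a family is then the support of the $dd^c$ of the sum of the Lyapunov exponents of the equilibrium measure. It detects the instability of the support $J_f$ of this measure, the \emph{small Julia set}. When $k\geq2$ this locus can have interior points. Bianchi and Taflin \cite{BT} found a one-parameter family in which every parameter bifurcates, and Dujardin \cite{Du1} obtained open sets of bifurcations in the space $\Hol_d(\P^k)$ of all endomorphisms of degree $d$. Further constructions are given in \cite{Ta,GTV}.

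Latt\`es maps are a natural test for the extent of this phenomenon. They minimize the sum of the exponents, which forces them to lie in the bifurcation locus \cite{BBD}, and Dujardin raised the problem of the robustness of bifurcations near them (see the open problems in \cite{Du1} and the discussion of \cite[Question 2.10]{Du2}). Berteloot and Bianchi \cite{BB} showed that the bifurcation locus has maximal Hausdorff dimension near isolated Latt\`es maps. Biebler \cite{Bie} proved that the Latt\`es maps of $\P^2$ of sufficiently high degree belong to the closure of its interior. Both results leave room for stable maps arbitrarily close to a Latt\`es map. We show that there are none, whatever the degree.

\begin{mainthm*}
Let $f_0$ be a Latt\`es map of degree $d\geq2$ of $\P^2$ or, more generally, of $\P^k$ with $k\geq 2$. Then $f_0$ has a neighbourhood $\mathcal N$ in $\Hol_d(\P^k)$ with the following properties:
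\begin{enumerate}
\item $\mathcal N$ is contained in the bifurcation locus;
\item every $f\in\mathcal N$ has a critical point in $J_f$.
\end{enumerate}
\end{mainthm*}

The first assertion comes from a dichotomy that holds in arbitrary families.

\begin{teo}\label{teo_families}
Let $(f_\lam)$ be a holomorphic family of endomorphisms of $\P^k$, $k\geq2$, such that $f_{\lam_0}$ is a Latt\`es map. For every $\lam$ close enough to $\lam_0$, either $\lam$ is in the bifurcation locus of the family, or $f_\lam$ has infinitely many preperiodic critical points in its small Julia set.
\end{teo}

The second alternative cannot be removed. Indeed, the symmetric product of a Latt\`es map of $\P^1$ is a Latt\`es map (see \cite{GHK}), and stability is dense among symmetric products of rational maps.

Our starting point is the mechanism of \cite{BT}. There, the critical set crosses an invariant line that carries a Latt\`es map, and the density of iterated preimages in this line turns the crossing into a Misiurewicz relation. The relation is shown to be non-persistent by specializing to a parameter where the postcritical set is known. A Latt\`es map of $\P^k$ has invariant hypersurfaces of the same kind, coming from the mirrors of a crystallographic group, and its critical set crosses them. We use these crossings, and the same specialization argument.

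The new difficulty is that the mirrors do not survive a perturbation. They are replaced by pieces of the postcritical set, some of which may avoid the small Julia set. We prove that, in the absence of bifurcations, all these pieces are asymptotically flat, and each critical component takes a well-defined time to drift away from its mirror. We then renormalize at a point where the fastest component crosses a mirror which is not orthogonal to it. The simplest model is the map $(x,y)\mapsto(x,\sqrt{y^2+c})$, which bends the line $y=x$ into a hyperbola unless $c=0$. This contradicts flatness.

Robust intersections between the postcritical set and a repeller were obtained in \cite{Du1} in two ways: by a topological argument, and by means of the blenders of Bonatti and D\'iaz \cite{BD}. Proposition \ref{prop_chain} below combines these two ideas. Repellers near Latt\`es maps were already used in \cite{BB,Bie}. Rescaling at a repelling point goes back to Tan Lei \cite{Tan}, and is applied to postcritical hypersurfaces in \cite{AB}.

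Section \ref{section_lattes} collects the facts about Latt\`es maps that we need (Theorem \ref{teo_properties}, proved in the appendix). In Section \ref{section_misiurewicz} we reduce the results above to Theorem \ref{teo_key}. The proof of that theorem takes the rest of the paper: we establish flatness in Section \ref{section_chains}, study the drift away from the mirrors in Section \ref{section_sheets}, and renormalize in Section \ref{section_crossing}.

\section{Latt\`es maps and their mirrors}\label{section_lattes}

We write $C_f$ for the critical set of $f$ and put $C_f^n:=f^n(C_f)$. Let $V:=\C^k$, with $k\geq2$. Following \cite{BL}, an endomorphism $f_0$ of degree $d$ is a \emph{Latt\`es map} if there are
\begin{itemize}
\item a discrete cocompact group $\Gg$ of affine unitary transformations of $V$,
\item a holomorphic map $\pi\colon V\to\P^k$ identifying $V/\Gg$ with $\P^k$,
\item an affine map $L$, with linear part $\sqrt d$ times a unitary map,
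\end{itemize}
such that $\pi\circ L=f_0\circ\pi$.

Let $\Gamma$ be the lattice of translations in $\Gg$. The \emph{order} $m(H)$ of an affine hyperplane $H$ is the order of its pointwise stabilizer in $\Gg$, and $H$ is a \emph{mirror} if $m(H)\geq2$. A mirror is \emph{fixed} if $LH$ is a translate of $H$ under $\Gamma$. We choose a set $\Aa$ of unit linear forms containing one equation for each direction of mirrors, and we refer to its elements as \emph{directions}.

\begin{teo}\label{teo_properties}
Let $f_0$ be a Latt\`es map of $\P^k$, $k\geq2$.
\begin{enumerate}
\item The stabilizer of every point of $V$ is generated by reflections. The family of mirrors is locally finite and $\Aa$ is finite. For every $\alpha\in\Aa$ there is $\beta\in\Aa$ which is neither proportional nor orthogonal to $\alpha$.
\item The order $m(H)$ divides $m(LH)$. The sets $C_{f_0}^n$ are contained in the image $M$ of the union of the mirrors, and $J_{f_0}=\P^k$.
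\item After replacing $f_0$ by an iterate, which can be taken arbitrarily high, and moving the origin, we have $L(z)=az$ with $a\in\C$, and the image of every mirror is a fixed mirror. The points of $\Gamma\otimes\Q$ are preperiodic modulo $\Gamma$, and the mirrors are affine subspaces defined over $\Q$.
\end{enumerate}
\end{teo}

From now on $f_0$ is normalized as in (3), with $|a|$ larger than a constant that depends only on $\Aa$ and is specified in \eqref{eq_a}. Periodic points and preimages under $L$ are always understood modulo $\Gamma$. A fixed mirror $H$ projects to a torus on which $L$ is expanding. Hence
\begin{equation}\label{eq_dense}
\mbox{the periodic points, and the iterated preimages of any point, are dense in $H$.}
\end{equation}

Let $\Hh$ be the family of hyperplanes $H$ such that $LH$ is a mirror. It is locally finite, invariant under $\Gamma$, and contains the mirrors. Let $\Omega_r$ be the set of points at distance greater than $r$ from all the hyperplanes of $\Hh$. Since $\pi$ is locally invertible off the mirrors, every $f$ close to $f_0$ has a unique holomorphic lift $\tilde f\colon\Omega_r\to V$ close to $L$. As $f\to f_0$, the difference $\tilde f-L$ tends to $0$ uniformly on each $\Omega_r$, together with its derivatives.

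Given a mirror $H$ of direction $\alpha$ and order $m$, we use the coordinates $(x,y)$ on $V$, where $x\in H$ is the orthogonal projection and $y=\alpha-\alpha(H)$. The map $\pi$ factors through a map $\pi_H$ defined on the space $V_H:=H\times\C$ with coordinates $(x,Y)$, $Y=y^m$. The map $\pi_H$ is locally invertible off the images of the other mirrors. When $H$ is fixed, $L$ induces the map $(x,Y)\mapsto(ax,a^mY)$ from $V_H$ to $V_{LH}$.

\section{Misiurewicz parameters and bifurcations}\label{section_misiurewicz}

In a holomorphic family $(f_\lam)$, a parameter $\lam_1$ is \emph{Misiurewicz} if there are $n\geq1$ and a repelling periodic point $w(\lam)\in J_{f_\lam}$, moving holomorphically near $\lam_1$, such that the relation $w(\lam)\in C^n_{f_\lam}$ holds at $\lam_1$ but not identically. By \cite[Theorem 1.6]{BBD}, these parameters belong to the bifurcation locus, in any family. The next lemma follows \cite[Section 2]{Du1}, with non-persistence checked by specialization as in \cite{BT}.

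\begin{lemma}\label{lemma_misiurewicz}
Let $(f_\lam)$ be a holomorphic family with $f_{\lam_0}=f_0$ and let $r>0$. The following holds for every $\lam$ close enough to $\lam_0$. If a point $w\in\pi^{-1}(C^n_{f_\lam})$ has its whole $\tilde f_\lam$-orbit in $\Omega_r$, then $\pi(w)\in J_{f_\lam}$ and $\lam$ is in the bifurcation locus.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the set of points whose $L$-orbit stays in $\Omega_{r/2}$. For $\lam$ in a small connected neighbourhood of $\lam_0$ and $z\in\Lambda$, the map $\tilde f_\lam$ has a contracting inverse branch $B(Lz,r/4)\to B(z,r/4)$. Composing these branches gives a unique point $w_z(\lam)$ whose orbit stays $r/4$-close to that of $z$. It is holomorphic in $\lam$, continuous in $z$, and $w_z(\lam_0)=z$.

The set $J_{f_\lam}$ is lower semicontinuous in $\lam$ (see \cite{DS}), so we may assume that it meets the projection of every ball of radius $r/4$. As it is closed and totally invariant, it contains $\pi(w_z(\lam))$. If $z$ is preperiodic, then $\pi(w_z(\lam))$ is preperiodic to a repelling cycle.

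The point $w$ of the statement equals $w_z(\lam)$, where $z=\lim_i a^{-i}\tilde f_\lam^i(w)$, and the orbit of $z$ stays in $\Omega_{3r/4}$. Closing up this orbit between two nearby points of $V/\Gamma$, at later and later times, gives preperiodic points $z_i\in\Lambda$ tending to $z$. The relation $\pi(w_z(\cdot))\in C^n$ holds at $\lam$. It fails at $\lam_0$, because $\pi(z)\notin M$. By Hurwitz's theorem, the same relation holds for $z_i$ at some parameters $\lam_i\to\lam$. The cycle on which $\pi(w_{z_i})$ lands is disjoint from $M$ at $\lam_0$, so it is not persistently postcritical. Hence the $\lam_i$ are Misiurewicz.
\end{proof}

\begin{teo}\label{teo_key}
No sequence of endomorphisms $f_j\to f_0$ has both of the following properties:
\begin{enumerate}
\item[(A)] for every $r>0$ and every large $j$, no point of $\bigcup_{n\geq1}\pi^{-1}(C^n_{f_j})$ has its whole $\tilde f_j$-orbit in $\Omega_r$;
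\item[(B)] for every $j$, the set $C_{f_j}\cap J_{f_j}$ contains only finitely many preperiodic points.
\end{enumerate}
\end{teo}

\begin{proof}[Proof of Theorem \ref{teo_families} and of the Main Theorem]
Replacing a family by an iterate changes neither the bifurcation locus, nor the small Julia sets, nor property (B). So we can use the normalization of Section \ref{section_lattes}. A sequence of parameters $\lam_j\to\lam_0$ violating Theorem \ref{teo_families} would satisfy (B), and also (A) by Lemma \ref{lemma_misiurewicz}. This proves Theorem \ref{teo_families}.

By a theorem of Fakhruddin \cite[Theorem 1.3]{Fa}, if $f$ lies outside a countable union of proper subvarieties of $\Hol_d(\P^k)$, then every infinite set of preperiodic points of $f$ is Zariski dense. Such maps are dense and have only finitely many preperiodic critical points. Since the bifurcation locus is closed, we get the first assertion of the Main Theorem.

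Finally, if $f_j\to f_0$ and $C_{f_j}\cap J_{f_j}=\emptyset$, then (B) is trivial and (A) follows from Lemma \ref{lemma_misiurewicz} and the total invariance of $J_{f_j}$. This gives the second assertion.
\end{proof}

\section{Chains and flatness}\label{section_chains}

We measure the angle between two hyperplanes by the norm of a unit equation of the first one restricted to the second. This is a distance between their directions. Fix $0<\theta<1/10$ such that distinct directions of $\Aa$ make angles greater than $10\theta$. A \emph{plaque} of radius $\rho$ centred at $z$ is a hypersurface through $z$ which is the graph, over the ball of radius $\rho$ in its tangent hyperplane at $z$, of a holomorphic function with derivative bounded by $\theta/10$.

\begin{lemma}\label{lemma_detour}
There is $\kappa\in(0,1)$, depending only on $\Aa$, such that the following holds for all small $\rho$. Let $(X_t)$ be plaques of radius $4\rho$ which continue each other analytically along the path $\gamma$ of their centres. Let $\Aa'\subset\Aa$ consist of directions making an angle at least $\theta/2$ with every $T_{\gamma(t)}X_t$, and let $\Hh'$ be the set of hyperplanes of $\Hh$ with direction in $\Aa'$. Then there is a path $\gamma'$ with $\gamma'(t)\in X_t$ and $|\gamma'-\gamma|\leq3\rho$ which stays at distance at least $\kappa\rho$ from $\Hh'$. An endpoint at distance at least $\rho$ from $\Hh'$ need not be moved.
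\end{lemma}

\begin{proof}
Consider one plaque $X$, with centre $z$. For small $\rho$, the ball $B(z,5\rho)$ meets at most one hyperplane of $\Hh'$ in each direction. Rescale by $1/\rho$ and view the unit equations of these hyperplanes, restricted to $X$, as functions on the ball of radius $4$ of $\C^{k-1}$. They are bounded by $10$ and their differentials at $0$ have norm at least $\theta/2$. Their product therefore lies in a compact family of non-zero holomorphic functions, which depends only on $\Aa$.

The complement of a hypersurface in a ball is dense and connected. By compactness, there are $0<\kappa<\kappa'<1$ with two properties. First, $X\cap B(z,\rho)$ contains a point at distance at least $\kappa'\rho$ from $\Hh'$. Second, any two such points of $X\cap B(z,2\rho)$ are joined in $X\cap B(z,5\rho/2)$ by an arc at distance at least $\kappa\rho$ from $\Hh'$. It remains to subdivide $\gamma$ finely, to choose such a point near each vertex, and to join consecutive points.
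\end{proof}

We can now state our requirement on $a$:
\begin{equation}\label{eq_a}
|a|\geq 10^4/(\kappa\theta).
\end{equation}

\begin{defi}
An \emph{$r$-chain} for $f$ is a family of plaques of radius $r$, contained in some $\pi^{-1}(C_f^n)$, which continue each other analytically along a (possibly constant) path $\gamma$ of centres in $\Omega_{3r}$. The chain is \emph{inert} if, for some $\alpha\in\Aa$, all its tangent hyperplanes along $\gamma$ make an angle less than $\theta$ with $\alpha$, and $\alpha(\gamma)$ has diameter less than $\theta r/2$. Otherwise it is \emph{active}.
\end{defi}

\begin{prop}\label{prop_chain}
Let $r$ be small and let $f$ be close enough to $f_0$, depending on $r$. If $f$ has an active $r$-chain, then some $\pi^{-1}(C^n_f)$ contains a point whose whole $\tilde f$-orbit lies in $\Omega_r$.
\end{prop}

\begin{proof}
The plaques of an $r$-chain lie in $\Omega_{3r/2}$. By compactness, it is enough to show that the image of the plaques of an active $r$-chain contains another active $r$-chain.

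Put $\rho:=5r/\kappa$ and let $X$ be a plaque of the chain, centred at $z$. By the Schwarz lemma and \eqref{eq_a}, $L(X)$ has slope at most $\theta/1000$ over the ball of radius $20\rho$ in its tangent hyperplane at $Lz$. So, for $f$ close to $f_0$, every point of $\tilde f(X)$ within $5\rho$ of $\tilde f(z)$ is the centre of a plaque of radius $4\rho$ in $\tilde f(X)$, whose tangent hyperplane there makes an angle at most $\theta/100$ with $T_zX$.

Suppose first that some $T_zX$ makes an angle at least $\theta$ with every direction. Lemma \ref{lemma_detour} with $\Aa'=\Aa$ gives a point $z'\in\tilde f(X)$, within $3\rho$ of $\tilde f(z)$, at distance at least $5r$ from $\Hh$. If all the angles at $z'$ are still at least $\theta$, the constant path at $z'$ is an active chain. Otherwise exactly one direction $\alpha$ makes an angle less than $\theta$, and this angle is at least $0.9\,\theta$. In the plaque centred at $z'$, take the arc above a segment of length $0.9\,r$ along which $\alpha$ grows fastest. Then $\alpha$ varies by at least $0.72\,\theta r$ on this arc, which thus carries an active chain.

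In the remaining case, by connectedness, all the tangent hyperplanes make an angle less than $\theta$ with one and the same $\alpha$. Since the chain is active, $\alpha(\tilde f\circ\gamma)$ has diameter at least $|a|\theta r/4\geq100\rho$. For small $r$, the values of $\alpha$ on the hyperplanes of $\Hh$ of direction $\alpha$ are more than $1000\rho$ apart. Choose a subpath along which $\alpha$ goes from the centre to the boundary of a disc of radius $50\rho$. One of its ends is at distance at least $25\rho$ from those values. Starting from that end, we find a subpath on which $\alpha$ varies by $12\rho$ and stays at distance at least $13\rho$ from them.

Apply Lemma \ref{lemma_detour} to this subpath, with $\Aa'=\Aa\setminus\{\alpha\}$. The new path stays at distance at least $5r$ from all of $\Hh$, and $\alpha$ varies on it by at least $6\rho$. Its tangent hyperplanes make an angle greater than $\theta$ with the other directions. So it carries an active chain.
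\end{proof}

In the rest of the paper we argue by contradiction. We fix a sequence $f_j\to f_0$ satisfying (A) and (B), and we pass to subsequences freely. By Proposition \ref{prop_chain},
\begin{equation}\label{eq_no_chain}
\mbox{for every small $r$ and every large $j$, the map $f_j$ has no active $r$-chain.}
\end{equation}

\begin{cor}\label{cor_flat}
Suppose that smooth hypersurfaces $X_j\subset\pi^{-1}(C^{n_j}_{f_j})$ converge, locally as graphs, to a connected smooth hypersurface $X$. Then $X$ is contained in a hyperplane parallel to a mirror.
\end{cor}

\begin{proof}
Otherwise $X$ contains a path which avoids $\Hh$ and on which no $\alpha\in\Aa$ is constant. If $r$ is small, nearby paths in $X_j$ carry active $r$-chains for all large $j$.
\end{proof}

\section{Sheets and escape times}\label{section_sheets}

Let $H$ be a hyperplane parallel to a mirror. We denote by $K_\eps(H)$ the set of $x\in H$ whose whole $L$-orbit stays at distance at least $4\eps$ from the hyperplanes of $\Hh$ that are not parallel to $H$. We put $K(H):=\bigcup_{\eps>0}K_\eps(H)$. Note that $x\in K(H)$ if and only if $Lx\in K(LH)$ and $Lx$ lies on no mirror transverse to $LH$. In particular, if $p$ is a periodic point of a fixed mirror and lies on no other mirror, then $p$ and all its iterated preimages belong to these sets.

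\begin{lemma}\label{lemma_carpet}
For small $\rho$, every path in $H$ is within $4\rho$ of a path in $K_{\kappa\rho/8}(H)$. An endpoint in $K_\rho(H)$ need not be moved. In particular, $K(H)$ is dense in $H$.
\end{lemma}

\begin{proof}
Start from the given path $\gamma_{-1}$. For $n\geq0$, let $\gamma_n$ be such that $L^n\gamma_n$ is obtained from $L^n\gamma_{n-1}$ by Lemma \ref{lemma_detour}, applied in $L^nH$ to all the other directions. The paths $\gamma_n$ converge uniformly. The later corrections move $L^n\gamma_n$ by at most $3\rho\sum_{i\geq1}|a|^{-i}\leq\kappa\rho/2$.
\end{proof}

Now let $H$ be a fixed mirror of order $m$, let $\eps$ be small, and put $\eta:=\theta\eps/(2|a|)$.

\begin{defi}
An \emph{$\eps$-sheet} of $f_j$ over $x\in K_\eps(H)$ is a graph $S=\{Y=h(x')\}\subset V_H$, where $h$ is holomorphic on the ball $B(x,\eps)$ of $H$ and $|h|\leq\eta^m$, such that $\pi_H(S)$ is contained in some $C^n_{f_j}$. Its \emph{height} is $|h(x)|^{1/m}$.
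\end{defi}

For large $j$, the map $f_j$ lifts on the box $\{|x'-x|<2\eps,\ |Y|<\eps^m\}$ to a map with values in $V_{LH}$. This lift is close to $(x',Y)\mapsto(ax',a^mY)$, uniformly in $x$ and $H$. Hence the image of $S$ contains a graph over $B(Lx,2\eps)$, bounded by $(\theta\eps)^m$, which we call the \emph{successor} of $S$. If the successor restricts to an $\eps$-sheet over $Lx$, we can repeat the operation. The \emph{escape time} $E(S)\in\{1,2,\dots,\infty\}$ is the first $n$ for which the $n$-th successor does not restrict to an $\eps$-sheet.

\begin{lemma}\label{lemma_limit}
Let $S_j$ be $\eps$-sheets of $f_j$. Up to an extraction and to translations by $\Gamma$, the sheets $S_j$ and their successors converge locally uniformly to graphs $\{Y=c\}$ and $\{Y=a^mc\}$, where $c$ is a constant. We have $c=0$ if and only if $E(S_j)\to\infty$. If $E(S_j)=e$ for all $j$, then
\[
\eta|a|^{-e}\leq|c|^{1/m}\leq\eta|a|^{1-e}.
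\]
\end{lemma}

\begin{proof}
Let $\{Y=h\}$ be a limit of sheets or of successors, with $h\not\equiv0$. Corollary \ref{cor_flat} applies to a local branch $y=h^{1/m}$. It gives $h=\ell^m$, where $\ell$ is affine and $\{y=\ell(x)\}$ is parallel to a mirror. The bound on $h$ implies $\|d\ell\|\leq\theta$, so this mirror is parallel to $H$ and $h$ is constant. The other assertions follow by applying this to finitely many successors.
\end{proof}

Thus, for large $j$, all the $\eps$-sheets and their successors are almost horizontal on smaller balls, and each step multiplies the height by $|a|$ up to a small additive error. In particular, if an $\eps$-sheet restricts to an $\eps'$-sheet, the two escape times differ by at most a constant depending on $\eps$ and $\eps'$.

A \emph{link} is a finite succession of operations of three kinds: continuing a sheet analytically, through $\eps$-sheets, along a path in $K_\eps(H)$; translating it by $\Gamma$; replacing it by its successor, when this restricts to an $\eps$-sheet. The \emph{length} of the link is the number of operations of the last kind. The following estimate is useful because it involves neither this length nor the lengths of the paths.

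\begin{lemma}\label{lemma_link}
Let $j$ be large, depending only on $\eps$. If a link of length $n$ leads from $S$ to $S'$, then either $E(S)=E(S')=\infty$ or $|E(S)-E(S')-n|\leq1$.
\end{lemma}

\begin{proof}
The translations can be ignored. Let $S_t$ be the sheets of the link, and let $n(t)$ be the length of the part that precedes $S_t$. Put $t_*:=\min_t(n(t)+E(S_t))$, which we may assume finite.

On the initial part of the link where $n(t)\leq t_*$, replace $S_t$ by its successor of order $t_*-n(t)$. This produces almost horizontal graphs of height at most $\theta\eps$, which continue each other along a single path in a set $K_\eps$. One of them does not restrict to a sheet, so its height is at least $0.9\,\eta$.

We claim that all the heights exceed $\eta/2$. Otherwise there is a subpath along which the height stays in $[\eta/2,\theta\eps]$ and varies by at least $0.4\,\eta$. Choose a continuous branch of $y=h^{1/m}$ along it. For a fixed $r$ much smaller than $\eta$, this gives an active $r$-chain, contradicting \eqref{eq_no_chain}.

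Consequently, none of these graphs has a successor which restricts to a sheet. So the initial part is the whole link, and $n(t)+E(S_t)\in\{t_*,t_*+1\}$ for every $t$.
\end{proof}

Property (B) is used only in the next lemma.

\begin{lemma}\label{lemma_finite}
Let $H$ be a fixed mirror and let $p\in K_\eps(H)$ be periodic. For large $j$, every $\eps$-sheet over $p$ has finite escape time.
\end{lemma}

\begin{proof}
Let $s_0$ be the period of $p$. Choose an iterated preimage $x_0\neq p$ of $p$ in $B(p,\eps/2)\cap H$, and join it to $p$ in this ball by a path in some $K_{\eps'}(H)$, with $\eps'<\eps/8$. The images of this path under the homotheties of centre $p$ and ratio $a^{-ns_0}$ lie in $K_{\eps'}(H)$. They join $p$ to distinct preperiodic points $x_n$.

Suppose that $E(S)=\infty$. By Lemmas \ref{lemma_limit} and \ref{lemma_link}, $S$ restricts over each $x_n$ to an $\eps'$-sheet with infinite escape time. Along the orbit of $x_n$, the inverse branches of the lift of $f_j$ are contractions between the boxes $\{|x'-L^ix_n|<\eps',\ |Y|<\eps'^m\}$. They determine a unique point $w_n$ whose orbit stays in these boxes, and $w_n\in S$ because all the successors are sheets.

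As in Lemma \ref{lemma_misiurewicz}, $\pi_H(w_n)$ is preperiodic and belongs to $J_{f_j}$. The $w_n$ are distinct, since the orbits of two distinct $x_n$ separate in $V$. As $\pi_H$ is finite-to-one on $S$ and $f_j$ is finite, this contradicts (B).
\end{proof}

We now turn to the sheets coming from the critical set. Since this set may have multiple components for $f_0$, we need an elementary remark.

\begin{remark}\label{remark_disc}
Let $Z\subset\C^{k-1}\times\C$ be an algebraic hypersurface of bounded degree. Let $Q$ be the product of the leading coefficient and of the discriminant, in the last variable, of a reduced equation of $Z$. Then $Z$ is a disjoint union of graphs over every ball where $Q$ does not vanish. Once normalized, $Q$ belongs to a fixed compact set of non-zero polynomials.
\end{remark}

Let $H$ be a hyperplane such that $L^lH$ is a fixed mirror, with $l\geq1$. Let $\Uu(H,l)$ be the open set of $x\in H$ with the following two properties: $L^lx$ lies on only one mirror; and, in a neighbourhood of $\pi(x)$ and for all large $j$, the critical set of $f_j^l$ is a finite (possibly empty) union of smooth graphs converging to $\pi(H)$.

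Apply Remark \ref{remark_disc} to a generic projection in an affine chart of $\P^k$, and extract so that the polynomials $Q$ converge. After a diagonal extraction, every $\Uu(H,l)$ contains the complement of a proper analytic subset of $H$. It is therefore dense and connected.

For $x\in\Uu(H,l)\cap K(H)$ and $\eps$ small, the images of the above graphs under $f_j^l$ give $\eps$-sheets over $L^lx$, whose heights tend to $0$. We call them \emph{critical sheets}, and we put
\[
\tau_j(H):=l+\min\{E(S): S\mbox{ a critical sheet over }L^lx\},
\]
with $\tau_j(H)=\infty$ when there is none. Up to an error which is bounded as $j\to\infty$, this does not depend on $\eps$ or $l$. It does not depend on $x$ either. Indeed, by Lemma \ref{lemma_carpet}, two choices are joined by a path in $\Uu(H,l)\cap K_{\eps}(H)$ for some $\eps$. The critical sheets can be continued along its image, and Lemma \ref{lemma_link} applies. Finally, we set
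\[
N_j:=\min_{H\in\Hh}\tau_j(H).
\]
The minimum is over finitely many classes modulo $\Gamma$, and $N_j\to\infty$.

By the chain rule, the critical values of $f_j^l$ near $\pi(x)$ are the images of those of $f_j$ near the points $\pi(L^ix)$, $i<l$. For large $j$, only the indices $i$ with $L^iH\in\Hh$ contribute. Choosing $x$ generic, we obtain, for each fixed $H$ and $i$,
\begin{equation}\label{eq_tau}
N_j-O(1)\leq\tau_j(H)\leq\tau_j(L^iH)+O(1).
\end{equation}

\begin{lemma}\label{lemma_feed}
Let $H$ be a fixed mirror, and let $p\in H$ be a point of period $s_0$ lying on no other mirror. Then $N_j<\infty$ for large $j$, and there is $\eps_0>0$ with the following property. For every large integer $b$ and for $j$ large, depending on $b$, the map $f_j$ has an $\eps_0$-sheet $\Sigma$ over $p$ with $|E(\Sigma)-(N_j-b)|\leq s_0$.
\end{lemma}

\begin{proof}
The iterated preimages of $H$ are dense among the hyperplanes parallel to $H$, so one of them, say $H'$, is not a mirror. If $L^lH'$ is a translate of $H$ under $\Gamma$, then $f_0^l$ is ramified along $\pi(H')$. Choose an iterated preimage $x$ of $p$ in $\Uu(H',l)$. A successor of fixed order of a critical sheet over $L^lx$ is a sheet over $p$. Its escape time is finite by Lemma \ref{lemma_finite}, and at least $N_j-O(1)$ by \eqref{eq_tau}. Taking $s_0$ more successors gives another sheet over $p$, with escape time smaller by $s_0$. We repeat this as many times as needed.
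\end{proof}

\section{Renormalization at a crossing}\label{section_crossing}

After an extraction, $N_j=\tau_j(H_1)$ for a fixed $H_1\in\Hh$. Let $\alpha$ be its direction, and let $\beta\in\Aa$ be neither proportional nor orthogonal to $\alpha$. Let $H$ be a fixed mirror of direction $\beta$ and order $m$, and choose $p\in H$ and $\eps_0$ as in Lemma \ref{lemma_feed}.

The intersection $H\cap H_1$ is non-empty and defined over $\Q$, so it contains a preperiodic point. By \eqref{eq_dense}, this point has an iterated preimage $q\in H$ with $|q-p|<\eps_0/4$, and $q$ lies on no other mirror. Put $R_\alpha:=\ker\alpha$ and $R_\beta:=\ker\beta$. The hyperplane $q+R_\alpha$ is an iterated preimage of $H_1$. Choose $l$ so large that $o:=L^lq$ is periodic and $o+R_\alpha$ is a mirror.

Let $G_0$ be the linear part of the stabilizer of $o$, and let $\Rr$ be the set of its reflecting hyperplanes. It contains $R_\alpha$ and $R_\beta$. Since $o$ is periodic, the mirrors $o+R$, $R\in\Rr$, are fixed, and the hyperplanes of $\Hh$ through $L^io$ are exactly the $L^io+R$.

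Let $u\colon V\to\C^k$ be the quotient by $G_0$, given by homogeneous invariants, and put $\Dd:=u(\bigcup_{R\in\Rr}R)$. Let $W=R_\beta\times\C$, with coordinates $(x,Y)$ and $Y=\beta^m$, be the quotient of $V$ by the reflections fixing $R_\beta$. Away from $R_\beta$ we identify $W$ locally with $V$. The map $u$ factors through a map $\psi\colon W\to\C^k$, whose critical set is the image of the hyperplanes $R\neq R_\beta$ of $\Rr$. We write $\delta_t$ for the maps induced by $v\mapsto tv$ on $W$ and on $\C^k$, so that $\psi\circ\delta_t=\delta_t\circ\psi$.

The formulas $\Phi(u(v))=\pi(o+v)$ and $\chi_0(v)=\pi(q+a^{-l}v)$ define charts of $\P^k$, near the origins of $\C^k$ and of $W$ respectively. If $s$ is a multiple of the period of $o$, then
\[
f_0^l\circ\chi_0=\Phi\circ\psi\qquad\mbox{and}\qquad f_0^s\circ\Phi=\Phi\circ\delta_{a^s}.
\]
Fix $\rho_0$ so small that $\Phi$ is injective on $u(B(0,2\rho_0))$, and that each ball $B(L^io,2\rho_0)$ meets only the hyperplanes of $\Hh$ passing through its centre. Let $B_t$ be the image of $B(0,t\rho_0)$ in $W$, and put $B:=B_1$.

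We give weight $1$ to $x$ and weight $m$ to $Y$. Let $\mathbb G$ be the group of automorphisms of $W$ of the form $(x,Y)\mapsto(P(x),\mu Y+Q(x))$, with $P$ affine and $\deg Q\leq m$. We begin with two local lemmas.

\begin{lemma}\label{lemma_rigid}
There are $\sigma_0,A_0>0$ with the following property. Let $F\colon B\to\C^k$ be holomorphic, with $\|F-\psi\|_B\leq\sigma\leq\sigma_0$ and $F(\Crit F\cap B_{3/4})\subset\Dd$.
\begin{enumerate}
\item There is an embedding $\Theta\colon B_{1/2}\to B$ with $F\circ\Theta=\psi$ and $\|\Theta-\id\|\leq A_0\sigma$.
\item There is $T\in\mathbb G$ with $\|T-\id\|_B\leq A_0\sigma$ such that, for $|t|\geq10$,
\[
\|\delta_t\circ F\circ T\circ\delta_t^{-1}-\psi\|_B\leq A_0\sigma/|t|,
\]
and $\delta_t\circ T^{-1}\circ\Theta(\{Y=0\})$ contains a graph over $\{|x|<\rho_0\}$ bounded by $A_0\sigma/|t|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $\sigma$, the restriction of $F$ to $B_{3/4}$ is proper over $\psi(B_{2/3})$. It is thus a covering over $\psi(B_{2/3})\setminus\Dd$. Put $B':=B_{2/3}\setminus\psi^{-1}(\Dd)$. Choose a connected compact set in $B'$ which carries the fundamental group of $B'$, and which is large enough that every point of $B_{3/5}$ lies in a holomorphic disc of $B_{2/3}$ with boundary in this set.

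Near this compact set, the inverse function theorem gives a solution $\Theta$ of $F\circ\Theta=\psi$ with $\Theta-\id=O(\sigma)$. It continues along every path of $B'$, without monodromy. Being bounded, it extends to $B_{2/3}$. The maximum principle and the Cauchy estimates give (1).

Write $\Theta=(\Theta_x,\Theta_Y)$, and let $P$ be the part of weight at most $1$ of $\Theta_x$. Then $X:=P^{-1}\circ\Theta_x$ equals $x$ up to terms of weight at least $2$. So $(X,Y)$ are coordinates at the origin which define the same filtration by weights. Let $\mu Y+Q(X)$ be the part of weight at most $m$ of $\Theta_Y$ in these coordinates, and put $T(x,Y):=(P(x),\mu Y+Q(x))$.

Both $T$ and $T^{-1}\circ\Theta$ are $O(\sigma)$-close to the identity. Moreover, the two components of $T^{-1}\circ\Theta-\id$ have weights at least $2$ and $m+1$ respectively. Hence $\Xi:=\delta_t\circ T^{-1}\circ\Theta\circ\delta_t^{-1}$ is $O(\sigma/|t|)$-close to the identity on $B_2$. Since $\delta_t\circ F\circ T\circ\delta_t^{-1}=\psi\circ\Xi^{-1}$, we get (2).
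\end{proof}

The non-orthogonality of $\alpha$ and $\beta$ enters through the second lemma.

\begin{lemma}\label{lemma_tangency}
Let $z\in R_\alpha$ lie on no other hyperplane of $\Rr$. In a neighbourhood of $z$, suppose that $F_n\to\psi$ and that smooth hypersurfaces $\Sigma_n$ converge as graphs to $\{\beta=\beta(z)\}$. Let $Z_n\subset\Crit F_n$ be closed hypersurfaces whose distance to $z$ tends to $0$. Assume that $F_n(\Sigma_n)$ is contained in the image under $u$ of an affine hyperplane, and that $F_n(Z_n)\subset u(\{\alpha=c_n\})$ with $c_n\to0$. Then $c_n=0$ for large $n$.
\end{lemma}

\begin{proof}
Let $e\geq2$ be the order of $o+R_\alpha$. We use coordinates $(x,y)$ adapted to $R_\alpha$ in the source, and $(x,Y)$ in the target, so that $\psi=(x,y^e)$. Taking the first component of $F_n$ as a new coordinate, we can write $F_n=(x,P_n(x,y))$.

Since $\beta$ is neither orthogonal nor proportional to $\alpha$, the limit of $\Sigma_n$ is a graph $y=\ell(x)$, where $\ell$ is affine, non-constant, and vanishes at $z$. Thus $\Sigma_n$ is a graph over $x$, and $F_n(\Sigma_n)$ is a graph $Y=\varphi_n(x)$ with $\varphi_n\to\ell^e$. By assumption, $\varphi_n=\ell_n^e$ with $\ell_n$ affine and non-constant. In particular, the only critical value of $\varphi_n$ is $0$.

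Replace $Z_n$ by one of its irreducible components in a small polydisc centred at $z$. It is a branched cover of the $x$-polydisc and converges to $\{y=0\}$. By Hurwitz's theorem, it meets $\Sigma_n$ at some point $w_n$. On $Z_n$, the function $P_n$ is a constant of modulus $|c_n|^e$, and $\partial_yP_n=0$. Hence $dP_n=0$ at the generic points of $Z_n$, and so on all of $Z_n$. Restricting to $\Sigma_n$, we see that $P_n(w_n)$ is a critical value of $\varphi_n$. So $c_n=0$.
\end{proof}

We now set up the renormalization. Fix a multiple $s$ of the period of $o$ with $|a|^s\geq 2A_0$, and put $\delta:=\delta_{a^s}$. For each $R\in\Rr$, choose a connected open set $O'_R\Subset R\cap B(0,\rho_0/4)$ whose closure avoids the other hyperplanes of $\Rr$, and a ball $O_R$ such that $O_R\cup a^{-s}O_R\Subset O'_R$. Two more constants, $\eps$ and then $\sigma$, will be chosen in Lemma \ref{lemma_scales}.

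Let $\chi$ be the Taylor polynomial of order $m$ of $\chi_0$, in an affine chart of $\P^k$. Then $\delta^n\circ\chi_0^{-1}\circ\chi\circ\delta^{-n}\to\id$ as $n\to\infty$. We replace $(\chi_0,\chi,l)$ by $(\chi_0\circ\delta^{-n},\chi\circ\delta^{-n},l+ns)$, with $n$ large. We may then assume that $\Phi^{-1}\circ f_0^l\circ\chi$ is within $\sigma/2$ of $\psi$ on $B$, that $\chi^{-1}(\pi(H))$ is a graph over $x$ bounded by $\sigma/2$, and that $\chi_0^{-1}\circ\chi$ is within $\sigma$ of the identity.

The additional iterates are locally invertible near $\pi(o)$. So, for large $j$, the critical set of $f_j^l$ in $\chi(B)$ lies in an algebraic hypersurface whose degree is bounded independently of $j$ and $\sigma$. The same is true of its preimage under $\chi\circ T$, for every $T\in\mathbb G$.

Let $\Sigma$ be an $\eps_0$-sheet of $f_j$ over $p$, with $E(\Sigma)\geq N_j/2$. The chart $\chi$ identifies its part near $q$ with a hypersurface $\Sigma^W$ of $B$.

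\begin{defi}
A sequence $T_0=\id,T_1,\dots,T_n$ in $\mathbb G$ is \emph{admissible} for $(j,\Sigma)$ if, for every $i$:
\begin{enumerate}
\item $F_i:=\Phi^{-1}\circ f_j^{l+is}\circ\chi\circ T_i$ is defined on $B$, and $\|F_i-\psi\|_B\leq\sigma$;
\item $T_i^{-1}(\Sigma^W)$ contains a graph $\Sigma_i$ over $\{|x|<\rho_0/2\}$, bounded by $\sigma$;
\item if $i\geq1$, then $T_i=T_{i-1}\circ T\circ\delta^{-1}$ with $\|T-\id\|_B\leq A_0\sigma$.
\end{enumerate}
\end{defi}

The sequence reduced to $T_0$ is admissible for large $j$, by Lemma \ref{lemma_limit}. With the notation of (3), we have
\begin{equation}\label{eq_renorm}
F_i=(\Phi^{-1}\circ f_j^s\circ\Phi)\circ F_{i-1}\circ T\circ\delta^{-1}.
\end{equation}
For small $\sigma$ and large $j$, the first factor is locally invertible on the relevant set. Hence $\Crit F_i=B\cap T_i^{-1}(\Crit F_0)$, and this set lies in an algebraic hypersurface of bounded degree.

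For $R\neq R_\beta$, let $Z_i(R)$ be the part of $\Crit F_i$ lying in a fixed thin tubular neighbourhood of $O'_R$. Put $Z_i(R_\beta):=\Sigma_i$.

\begin{lemma}\label{lemma_scales}
There is $\eps>0$ such that the following holds if $\sigma$ is small and $j$ is large. For every admissible sequence and every $R\in\Rr$, there are points $v_0,\dots,v_n\in O_R$, with $o+v_i\in K_\eps(o+R)$, such that:
\begin{enumerate}
\item over $B(v_i,2\eps)$, the set $Z_i(R)$ is a non-empty union of graphs, and their images under $\Phi\circ F_i$ define a finite set $\Ss_i(R)$ of $\eps$-sheets over $o+v_i$;
\item every element of $\Ss_i(R)$ leads to an element of $\Ss_{i+1}(R)$ by a link of length $s$, and every element of $\Ss_{i+1}(R)$ is obtained in this way.
\end{enumerate}
After an extraction, $v_0$ can be chosen independent of $j$ and $\Sigma$.
\end{lemma}

\begin{proof}
For $R\neq R_\beta$, let $Q_i$ be the polynomial on $R$ that Remark \ref{remark_disc} attaches to the lift of $\Crit F_i$ to $V$ and to the orthogonal projection on $R$. For $R=R_\beta$, put $Q_i:=1$. These polynomials lie in a compact set of non-zero polynomials which does not depend on $\sigma$. The constants $\rho_1,\rho_2,\rho_3,\eps$ below depend only on this set and on the choices made before $\sigma$.

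By compactness, we can find $v_i\in O_R$ at distance at least $2\rho_1$ from $\partial O_R\cup\{Q_i=0\}$ and, if $i\geq1$, with $a^{-s}v_i$ at distance at least $2\rho_1$ from $\{Q_{i-1}=0\}$. By Lemma \ref{lemma_carpet}, we can move $v_i$ by less than $\rho_1$ so that $o+v_i\in K_{\rho_2}(o+R)$. If $\rho_2$ is small, the choice of $\rho_0$ ensures that $o+a^{-s}v_i\in K_{\rho_2}(o+R)$ as well.

By compactness again, $v_i$ and $a^{-s}v_{i+1}$ are joined in $O'_R$ by a path at distance at least $\rho_3$ from $\partial O'_R\cup\{Q_i=0\}$. Lemma \ref{lemma_carpet} turns it into a path $\gamma_i$ with the same endpoints, at distance at least $3\eps$ from this set, such that $o+\gamma_i\subset K_\eps(o+R)$.

Now take $\sigma$ small. Over every ball of radius $2\eps$ centred on $\gamma_i$, or at $v_n$ when $i=n$, the set $Z_i(R)$ is a non-empty union of graphs, which are uniformly close to $R$. Their images under $\Phi\circ F_i$ thus contain $\eps$-sheets, of height so small that their first $s$ successors are again sheets. This proves (1).

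Continuation along $o+\gamma_i$ maps $\Ss_i(R)$ onto the analogous set of sheets over $o+a^{-s}v_{i+1}$. The map $T\circ\delta^{-1}$ is $O(\sigma)$-close to $\delta^{-1}$ and pulls $Z_i(R)$ back to $Z_{i+1}(R)$ near $v_{i+1}$. By \eqref{eq_renorm}, the $s$-th successors of those sheets are exactly the elements of $\Ss_{i+1}(R)$. This proves (2).

Finally, $Q_0$ depends only on $j$ once $\sigma$ is fixed, and we can assume that it converges.
\end{proof}

Let $e_i(R)$ be the smallest escape time in $\Ss_i(R)$. Lemma \ref{lemma_link} gives $|e_i(R)+is-e_0(R)|\leq1$, or both times are infinite.

For $R\neq R_\beta$, the point $q+a^{-l}v_0$ belongs to $\Uu(q+R,l)\cap K(q+R)$, and $\Ss_0(R)$ consists of the corresponding critical sheets. So $e_0(R)=\tau_j(q+R)+O(1)$. For $R=R_\beta$, the element of $\Ss_0(R_\beta)$ is obtained, up to a change of $\eps$, by continuing $\Sigma$ along a fixed path in $K(H)$ and taking $l$ successors. So $e_0(R_\beta)=E(\Sigma)+O(1)$.

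Recall that $q+R_\alpha$ is an iterated preimage of $H_1$. By \eqref{eq_tau}, there is a constant $A_1$, independent of $j$, $\Sigma$, $i$ and of the admissible sequence, such that
\begin{equation}\label{eq_times}
\begin{gathered}
e_i(R)\geq N_j-is-A_1\quad(R\neq R_\beta),\qquad e_i(R_\alpha)\leq N_j-is+A_1,\\
|e_i(R_\beta)-E(\Sigma)+is|\leq A_1.
\end{gathered}
\end{equation}

Next we describe the limits of the renormalized maps. Suppose that, along admissible sequences with $j\to\infty$, the pairs $(F_n,\Sigma_n)$ converge to $(F,\Sigma_\infty)$, and that the points $v_n$ and the sheets in each $\Ss_n(R)$ converge. By Lemma \ref{lemma_limit}, the limit sheets are horizontal.

If $\sigma$ is small, every irreducible component of $\Crit F$ that meets $B_{3/4}$ comes within $\eps/2$ of all the points of $O_R$, for some $R\neq R_\beta$. Indeed, as $\sigma\to0$, any limit of such components is a non-empty hypersurface contained in $\Crit\psi$. So this component contains a limit of graphs of $Z_n(R)$, and analytic continuation gives the following.

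\smallskip
\begin{itemize}
\item[$(*)$] Every component of $\Crit F$ meeting $B_{3/4}$ is mapped by $F$ into $u(\{\omega=c\})$, where $\omega\in\Aa$ is the direction of some $R\neq R_\beta$, and $|c|$ is the height of a limit of sheets of $\Ss_n(R)$. Every such limit sheet comes from a component. Likewise, $F(\Sigma_\infty)\subset u(\{\beta=c\})$, where $|c|$ is the height of the limit of $\Ss_n(R_\beta)$.
\end{itemize}
\smallskip

We shall also use the following observation. Suppose that $F\circ\Theta=\psi$ as in Lemma \ref{lemma_rigid}, that $\Sigma_\infty$ is a graph bounded by $\sigma$, and that $F(\Sigma_\infty)\subset u(\{\beta=c\})$. Then $\Theta^{-1}(\Sigma_\infty)$ is $O(\sigma)$-close to $\{Y=0\}$, and it comes from one of the hyperplanes $g\{\beta=c\}$, $g\in G_0$. For small $\sigma$ this hyperplane has direction $\beta$. Therefore
\begin{equation}\label{eq_sigma}
\Theta^{-1}(\Sigma_\infty)\subset\{Y=c'\},\qquad\mbox{with }|c'|=|c|^m=O(\sigma).
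\end{equation}
We fix $\sigma$ small enough for all the statements above.

\begin{lemma}\label{lemma_extend}
There is $e_*$ such that, for large $j$ and every $\Sigma$, each admissible sequence with $e_n(R)\geq e_*$ for all $R\in\Rr$ can be extended by one more term.
\end{lemma}

\begin{proof}
Otherwise there are admissible sequences which cannot be extended, with $j\to\infty$ and $e_n(R)\to\infty$ for every $R$. Take a limit $(F,\Sigma_\infty)$. By Lemma \ref{lemma_limit}, all the constants $c$ in $(*)$ vanish. So Lemma \ref{lemma_rigid} applies and gives $\Theta$ and $T$, and \eqref{eq_sigma} shows that $\Sigma_\infty$ coincides with $\Theta(\{Y=0\})$ near the origin.

Put $T_{n+1}:=T_n\circ T\circ\delta^{-1}$. By \eqref{eq_renorm}, $F_{n+1}$ converges uniformly on $B$ to $\delta\circ F\circ T\circ\delta^{-1}$, which is within $A_0\sigma/|a|^s\leq\sigma/2$ of $\psi$. In the same way, $\Sigma_{n+1}$ converges to a graph bounded by $\sigma/2$. So the extended sequence is admissible for large $j$, a contradiction.
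\end{proof}

\begin{proof}[Proof of Theorem \ref{teo_key}]
Fix a large integer $b$ and, for large $j$, let $\Sigma$ be the sheet given by Lemma \ref{lemma_feed}. By \eqref{eq_times}, along any admissible sequence, $e_i(R_\beta)$ is the smallest of the $e_i(R)$, and the length of the sequence is bounded in terms of $N_j$. Starting from $T_0$ and applying Lemma \ref{lemma_extend} repeatedly, we thus reach an admissible sequence with $e_n(R_\beta)<e_*$. Then $|N_j-b-ns|\leq A_1+s_0+e_*$. By \eqref{eq_times}, there is $A_2$, independent of $b$ and $j$, such that
\[
e_n(R_\beta)<e_*,\qquad e_n(R)\geq b-A_2\quad(R\neq R_\beta),\qquad e_n(R_\alpha)\leq b+A_2.
\]

Let $j\to\infty$ with $b$ fixed, and let $(F^b,\Sigma^b)$ be a limit of $(F_n,\Sigma_n)$. Lemma \ref{lemma_limit} and $(*)$ give three properties.
\begin{enumerate}
\item We have $F^b(\Sigma^b)\subset u(\{\beta=c_b\})$, with $\eta|a|^{-e_*}\leq|c_b|\leq\eta$.
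\item Every component of $\Crit F^b$ meeting $B_{3/4}$ is mapped into a set $u(\{\omega=c\})$, where $\ker\omega\in\Rr$ and $|c|\leq\eta|a|^{1+A_2-b}$.
\item Some component $Z^b$ of $\Crit F^b$, which contains a graph close to $R_\alpha$ over a ball of radius $2\eps$, is mapped into $u(\{\alpha=c'_b\})$, with $0<|c'_b|\leq\eta|a|^{1+A_2-b}$.
\end{enumerate}

Now let $b\to\infty$, and let $(F,\Sigma_\infty)$ be a limit of $(F^b,\Sigma^b)$. By (2), we have $F(\Crit F\cap B_{3/4})\subset\Dd$, so $F\circ\Theta=\psi$ by Lemma \ref{lemma_rigid}. By (1) and \eqref{eq_sigma}, the hypersurface $\Theta^{-1}(\Sigma_\infty)$ is a piece of $\{Y=c'\}$, where $c'\neq0$ and $c'=O(\sigma)$.

Since $\beta$ does not vanish identically on $R_\alpha$, there is a point $z\in R_\alpha$, close to the origin, with $\beta(z)^m=c'$. We can take $z$ on no other hyperplane of $\Rr$, because a linear form which vanishes on an affine hyperplane of $R_\alpha$ not containing $0$ vanishes on all of $R_\alpha$.

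By (3), a limit of the hypersurfaces $\Theta^{-1}(Z^b)$ contains an open piece of $R_\alpha$. It therefore contains $z$. So Lemma \ref{lemma_tangency} applies to $F^b\circ\Theta$, $\Theta^{-1}(\Sigma^b)$ and $\Theta^{-1}(Z^b)$. It gives $c'_b=0$ for large $b$ along our subsequence, which contradicts (3).
\end{proof}

\appendix
\section{Proof of Theorem \ref{teo_properties}}

These facts are classical, and we recall the arguments for the convenience of the reader.

By Bieberbach's theorem, $\Gamma$ is a lattice of finite index in $\Gg$. Let $G$ be the finite group of linear parts of $\Gg$. Since $V/\Gg$ is smooth, the theorem of Chevalley, Shephard and Todd shows that the stabilizers are generated by reflections. The mirrors form a locally finite family because the action is proper, and $\Aa$ is finite because $G$ is.

The normal subgroup $\Gg'$ generated by the reflections contains all the stabilizers. So $V/\Gg'\to\P^k$ is a covering, whence $\Gg'=\Gg$. The $G$-invariant Hermitian forms on $V$ embed in the invariant part of $H^2(V/\Gamma,\C)$, which is $H^2(\P^k,\C)$ and has dimension one. Thus $G$ acts irreducibly. If $\alpha$ were orthogonal to all the other elements of $\Aa$, it would be an eigenvector of every reflection, and hence of $G$. This is impossible for $k\geq2$, which proves (1).

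For $g\in\Gg$ we have $\pi\circ L\circ g=\pi\circ L$. By Baire's theorem, $Lg=g'L$ for some $g'\in\Gg$. So $L\Gg L^{-1}\subset\Gg$, and $m(H)$ divides $m(LH)$. The relation $f_0^n\circ\pi=\pi\circ L^n$ shows that the critical values of $f_0^n$ are critical values of $\pi$, that is, points of $M$. The equilibrium measure is the image of the Haar measure of $V/\Gamma$, so it has full support. This proves (2).

The linear part of $L$ normalizes the finite group $G$. One of its powers therefore commutes with $G$, and is a scalar $a$ by Schur's lemma. We pass to the corresponding iterate and put the origin at the fixed point of $L$. Then $a\Gamma\subset\Gamma$, so the points of $\Gamma\otimes\Q$ are preperiodic. The map $L$ acts on the finite set of mirrors modulo $\Gamma$, and arbitrarily high iterates of this action are idempotent. For such an iterate, the image of every mirror is fixed.

Finally, let $H$ be a mirror of direction $\alpha$. The hyperplane $\ker\alpha$ is the fixed space of an element of $G$, so it is defined over $\Q$. Since $LH$ is fixed, $(a^2-a)\alpha(H)\in\alpha(\Gamma)$. Hence $\alpha(H)\in\alpha(\Gamma\otimes\Q)$, and $H$ is defined over $\Q$. This proves (3). \qed

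\end{document}
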